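\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Singularities of $G_2$-instantons form in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmk}{Remark}

\newcommand{\cf}{\emph{cf.} }
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Ext}{Ext}
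\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\maketitle

\begin{abstract}
We show that smooth $G_2$-instantons with structure group $SO(3)$ on a compact 7-manifold can develop non-removable singularities along a path of $G_2$-structures, in a way that no small perturbation of the path avoids. Neither reducible connections nor associative cycles are involved, and across the wall the underlying bundle changes its topological type. The construction is based on the monad of a Fueter map passing through zero.
\end{abstract}

Donaldson and Thomas \cite{DT} proposed to count $G_2$-instantons on a compact 7-manifold. In the framework of Donaldson and Segal \cite{DS}, the $G_2$-structure is a closed definite 4-form $\psi$ tamed by a closed 3-form, and an instanton is a connection with $F_A\wedge\psi=0$. The fate of the count depends on one question: \emph{how can instantons degenerate along a generic path of such structures?} Compactness theory \cite{Nakajima}\cite{Tian} allows bubbling along associatives, and the formation of non-removable singularities. Bubbling is governed by Fueter sections and is expected in codimension one \cite{DS}\cite{Walpuski}, and the counterterms proposed in \cite{DS}\cite{Haydys}\cite{DW} are designed to compensate for it.

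Singularity formation is understood mostly through Hermitian Yang-Mills (HYM) connections on 3-folds. Chen and Sun \cite{ChenSun} found point singularities with flat tangent cone. Li \cite{Li} constructed a singular HYM connection on $\C^3$ as a model for the zero of a Fueter section. Recently Chen \cite{Chen} realized the singularity of \cite{ChenSun} as a limit of smooth rank two connections. Deformation theories for isolated conical singularities are developed in \cite{Wang}\cite{GW}. Degenerations of holomorphic bundles, however, happen in \emph{complex} codimension at least one, and a real path can go around them. To our knowledge it has remained open whether the singularities of rank two $G_2$-instantons can likewise be avoided by a generic path.

\begin{rmk}
Convergence of instantons will mean convergence modulo gauge away from a closed \emph{blow-up set} of finite 3-dimensional Hausdorff measure. The limit has \emph{non-removable singularities} if it is not the restriction of a smooth connection on any bundle over the whole manifold.
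\end{rmk}

We prove that they cannot be avoided, even arbitrarily close to torsion-free structures.

\begin{thm}\label{main}
There are a simply connected Calabi-Yau 3-fold $X$, a closed ball $B\subset X$, and non-isomorphic $SO(3)$-bundles $E_0,E_1$ over $Y=S^1\times X$ with the same $w_2$ and $p_1$, which have the following property.

Fix $k\geq 10$ and a small $\epsilon>0$, and let the circle be sufficiently long. Let $\cU$ be the set of smooth closed 4-forms within $C^k$-distance $\epsilon$ of the torsion-free product structure. Then the moduli space of smooth $SO(3)$-instantons over $\cU$ has an open and closed part $\bigcup_{\psi\in\cU}M(\psi)$, consisting of irreducible connections, and $\cU$ has nonempty open subsets $\cU_0,\cU_1$, such that:
\begin{enumerate}
\item For $\psi\in\cU_j$, the set $M(\psi)$ consists of one unobstructed instanton, and its bundle is $E_j$.
\item For every smooth path $\psi^\tau$ in $\cU$ from $\cU_0$ to $\cU_1$, there are $\tau_i\to\tau_*$ and $A_i\in M(\psi^{\tau_i})$ on $E_0$ which converge to an irreducible $\psi^{\tau_*}$-instanton with non-removable singularities. The blow-up set lies in $S^1\times B$, which supports no associative cycle.
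\item Some of these paths stay in a fixed cohomology class. For a nonempty open set of paths, the blow-up set lies in an embedded 7-ball.
\end{enumerate}
\end{thm}

All structures in $\cU$ are tamed by the parallel 3-form of the product. Thus singularities form along a wall which separates a ball in the space of tamed structures. At this wall the moduli space on a fixed bundle has an end which counterterms attached to associative cycles or reducible connections do not account for. We do not determine the fine structure of the singular set, nor the part of the moduli space outside $M(\psi)$, and the torsion-free structure at the centre of $\cU$ has holonomy $SU(3)$.

The mechanism is suggested by \cite{Li}. There a Fueter map is a holomorphic map from $\C$ to the moduli space $\C^2/\Z_2$ of framed one-instantons, and the zero $z\mapsto(z^{1/2},0)$ produces a singular connection. For smooth connections the map should lift to $\C^2$, and the typical way to acquire a zero is $z\mapsto (z,s)$ with a complex parameter $s\to0$. In dimension seven $s$ may depend on the extra coordinate $t$, and \emph{a loop $s(t)$ meets the origin in real codimension one}. The sheaf of \cite{Li} also enters the proof. Our degenerating bundle has a singular competitor with two points of that type, and their topology keeps smooth instantons away from it.

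Our proof needs no analysis at the singular points. We first find this degeneration for a rigid bundle on an explicit family of Calabi-Yau 3-folds, and classify all nearby sheaves. The local singularity is the one of \cite{ChenSun}\cite{Chen}. A Chern-Simons argument then traps the nearby $G_2$-instantons, uniformly in the length of the circle. For a slowly traversed loop $s(t)$ exactly one instanton is trapped, and its bundle detects the parity of the winding number. The theorem follows by degree theory.

\section{A degeneration from Serre construction}

Two local models will appear.

\begin{eg}\label{nullcorrelation}
(Null correlation bundle) Let $\cN$ be the cohomology bundle over $\C^4\setminus\{0\}$ of the monad
\[
\underline{\C}\xrightarrow{\alpha=(z_1,z_2,z_3,z_4)^t}\underline{\C^4}\xrightarrow{\beta=(-z_2,z_1,-z_4,z_3)}\underline{\C}.
\]
With $(z_3,z_4)=(z,s)$ this is the ADHM monad of the Fueter map $z\mapsto(z,s)$. The section $(z_1,z_2,0,0)^t$ of $\cN$ vanishes transversely along the two planes $\{z_1=z_2=0\}$ and $\{z_3=z_4=0\}$. Topologically $\cN\oplus\C\alpha\oplus\C\beta^\dag=\underline{\C^4}$.
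\end{eg}

\begin{eg}\label{euler}
(Euler singularity) We use this name for the germ of $\cO^3/(z_1,z_2,z_3)^t$ at $0\in\C^3$. By the Koszul complex it is the sheaf considered in \cite{Li}. Its restriction to $S^5$ is associated to the $SU(2)$-bundle $SU(3)\to S^5$. Since $\pi_4(SU(3))=0$ and $\pi_4(SU(2))\neq0$, this bundle is nontrivial. Hence so is the associated $SO(3)$-bundle, which therefore \emph{does not extend over the ball}.
\end{eg}

Let $x,y,u,v,w,z$ be the coordinates on $\PP=\PP(1,1,2,2,3,3)$. Choose a general quintic $h$ and then a general sextic $g$, and put
\begin{equation}\label{family}
q_s=v^2-uy^2-su^2,\qquad f_s=xh+zw+q_s\,(u-y^2),\qquad X_s=\{f_s=g=0\}.
\end{equation}
The 4-fold $\{f_0=0\}$ is smooth where $x\neq0$, by Bertini. It meets the two singular lines of $\PP$ in finitely many points. Its other singular points lie among the singular points of the reduced curve $\{x=z=w=q_0(u-y^2)=0\}$. As $|\cO(6)|$ has no base points, $X_0$ is smooth and avoids the singular lines of $\PP$. We obtain a smooth family $\cX\to\Delta$ of 3-folds with trivial canonical bundle over a small disc, which we shrink when necessary.

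The class $H=c_1(\cO(1))$ has $H^3=1$, and $H^1(\cO(j))=H^2(\cO(j))=0$ for all $j$. The link of the affine cone is 2-connected \cite{Hamm} and the circle acts freely on it. So $X_s$ is simply connected and has torsion-free cohomology, generated by $H$ in degree 2 and by $H^2$ in degree 4. From $\chi(\cO(1))=2$ we get $c_2(X_s)\cdot H=22$. A rank two reflexive sheaf $\cG$ with $c_1=H$ is slope stable if and only if $H^0(\cG(-1))=0$, and it is never strictly semistable.

At the vectors $n_0=(0,0,1,0,0,0)$ and $n_\pm=(0,1,1,\pm1,0,0)$, genericity gives
\begin{equation}\label{generic}
g(n_0)\neq0,\qquad h(n_\pm)\neq0,\qquad \frac{g(n_+)}{h(n_+)}\neq\frac{g(n_-)}{h(n_-)},
\end{equation}
while $h(n_0)=0$ because $h$ has odd degree. The equations $x=y=v=z=0$ define one point $p\in X_0$, at which $uw\neq0$. Near $p$ we normalize $u=1$ and solve (\ref{family}) for $w,z$, so that $(x,y,v,s)$ are local coordinates on $\cX$.

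We use the Serre correspondence in the form of \cite{Hartshorne}. For a local complete intersection curve $C\subset X_s$ we have $\Ext^1(I_C(1),\cO)=H^0(\omega_C(-1))$, and a section $\xi$ with isolated zeros defines a reflexive extension
\begin{equation}\label{serre}
0\to\cO\to\cG\to I_C(1)\to0
\end{equation}
with $c_1=H$ and $c_2=[C]$. Where $C=\{k_1=k_2=0\}$, the sheaf $\cG$ is $\cO^3/(\xi,k_2,-k_1)^t$, and the three generators map to $0,k_1,k_2$. The number of zeros of $\xi$ is $c_3(\cG)$. Every rank two reflexive sheaf has $c_3\geq0$, with equality exactly when it is locally free.

The first curve we use is
\[
\Gamma_s=\{x=z=q_s=g=0\}\subset X_s .
\]
It has degree 2 and $\omega_{\Gamma_s}=\cO(2)$. The sections of $\cO_{\Gamma_s}(j)$ form the degree $j$ part of $R=\C[y,u,v,w]/(q_s,g)$. Thus $H^0(\omega_{\Gamma_s}(-1))=\C y$, and we let $\cR_s$ be the extension defined by $y$.

\begin{lem}\label{Rlemma}
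The $\cR_s$ form a flat family of stable reflexive sheaves with $(c_1,c_2,c_3)=(H,2H^2,2)$, with $h^0=2$ and no higher cohomology. The sheaf $\cR_0$ is singular only at $p$, and for $s\neq0$ the sheaf $\cR_s$ has two Euler singularities. Every small flat deformation of $\cR_0$ to a sheaf on $X_s$ is isomorphic to $\cR_s$.
\end{lem}

\begin{proof}
The zeros of $y$ on $\Gamma_s$ are near $p$, where $\Gamma_s=\{x=v^2-y^2-s=0\}$ and
\begin{equation}\label{localR}
\cR_s\cong\cO^3/(y,\ v^2-y^2-s,\ -x)^t .
\end{equation}
This gives flatness, the singularities and $c_3$. Stability follows from (\ref{serre}). We have $H^0(I_{\Gamma_s}(1))=\C x$ and $H^1(I_{\Gamma_s}(1))=0$. The connecting map $H^2(I_{\Gamma_s}(1))\to H^3(\cO)$ is Serre dual to the extension class, so it is an isomorphism of lines. This gives the cohomology.

The sections of the normal bundle of $\Gamma_0$ in $X_0$ form the kernel of
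\[
(h,\ w,\ u-y^2):R_1\oplus R_3\oplus R_4\to R_6 .
\]
The dimensions are $1+4+6$ and $10$. Modulo $w$ and $u-y^2$, the degree 6 part of $\C[y,u,v,w]/(q_0)$ is identified with $\C^2$ by evaluation at $n_\pm$, and by (\ref{generic}) it is spanned by $yh$ and $g$. So the map is onto and its kernel is a line. The germ at $\Gamma_0$ of the relative Hilbert scheme of $\cX/\Delta$ therefore embeds in $\C^2$.

By semicontinuity, a curve near $\Gamma_0$ admits at most one nonsplit extension (\ref{serre}) up to scale. Since $\cR_s$ is simple, taking zero schemes of sections defines an injective holomorphic map from a germ of the surface $\bigcup_s\PP H^0(\cR_s)$ to this Hilbert scheme. An injective holomorphic map between 2-dimensional manifolds is open, so every curve near $\Gamma_0$ arises in this way. Finally, since $H^1(\cR_0)=0$, the section defining $\Gamma_0$ persists under any small flat deformation of $\cR_0$. Its zero scheme deforms flatly, by the Hilbert-Burch resolution, and determines the deformed sheaf.
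\end{proof}

The curve $\Gamma_0$ has a node at $p$, which $\Gamma_s$ smooths. Alternatively one can pull the two branches apart, and this produces vector bundles.

\begin{lem}\label{Elemma}
The normalization $\nu:\tilde C_0\to\Gamma_0$ has genus 2. It deforms to smooth curves $C_s\subset X_s$, $s\neq 0$, with $\omega_{C_s}\cong\cO(1)$, and there is a rank two bundle $\cE$ over $\cX\setminus\{p\}$, such that:
\begin{enumerate}
\item Every map from a genus 2 curve to $X_s$ which is close to $\nu$, and pulls $\cO(1)$ back to the canonical bundle, parametrizes $C_s$ if $s\neq0$, and $\Gamma_0$ if $s=0$.
\item Near $p$ the bundle $\cE$ is isomorphic to $\cN$ in suitable coordinates. Over $X_0\setminus\{p\}$ it is isomorphic to $\cR_0$.
\item For $s\neq0$, the restriction $\cE_s=\cE|_{X_s}$ is the nonsplit extension (\ref{serre}) for $C_s$. It is stable, and $H^1(\End\cE_s)=0$.
\end{enumerate}
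\end{lem}

\begin{proof}
The canonical ring of a genus 2 curve has generators $a,b,c$ of degrees $1,1,3$, and one relation of degree 6. Consider the 20-dimensional space of graded maps $\varphi=(x,y,u,v,w,z)$ with entries in $\C[a,b,c]$, and the element
\[
\varphi_0=(0,\ b,\ a^2,\ ab,\ c,\ 0).
\]
By Bertini $\tilde C_0=\{\varphi_0^*g=0\}\subset\PP(1,1,3)$ is a smooth curve of genus 2. The map $\varphi_0$ identifies $\tilde C_0\cap\{b\neq0\}$ with $\Gamma_0\setminus\{p\}$. It sends the two remaining points $(\pm1,0,c_0)$ to $p$, along the branches $v=\pm y$. So it is the normalization.

A map as in (1) is given by some $\varphi$ near $\varphi_0$ for which $\varphi^*f_s$ and $\varphi^*g$ are both multiples of the sextic relation. Equivalently, for some small $\lambda\in\C$,
\begin{equation}\label{plane}
\varphi^*(f_s+\lambda g)=0\quad\text{in }\C[a,b,c]_6\cong\C^{12}.
\end{equation}
The linearization at $(\varphi,\lambda,s)=(\varphi_0,0,0)$ is
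\[
\dot x\,\varphi_0^*h+\dot\lambda\,\varphi_0^*g+\dot z\,c+b(a^2-b^2)(2a\dot v-b\dot u-2a^2\dot y)=\dot s\,a^4(a^2-b^2).
\]
The third and fourth terms span the sextics vanishing at $(1,0,0)$ and $(\pm1,1,0)$. These points map to $n_0$ and $n_\pm$. Writing $\dot x=\kappa a+\kappa' b$ and evaluating there, we obtain
\[
\dot\lambda\,g(n_0)=\dot s,\qquad (\kappa'\pm\kappa)\,h(n_\pm)+\dot\lambda\,g(n_\pm)=0 .
\]
By (\ref{generic}), the derivative in $(\varphi,\lambda)$ is surjective, and $\kappa\neq0$ when $\dot s=1$. The kernel of this derivative has dimension $21-12=9$. That is also the dimension of the group of graded automorphisms of $\C[a,b,c]$, which acts on the solutions, freely at $\varphi_0$. So for each small $s$ the nearby solutions of (\ref{plane}) form one local orbit, with a representative $\varphi_s$ holomorphic in $s$. Let $C_s$ be the image of $\tilde C_s=\{\varphi_s^*g=0\}$. This proves (1).

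The surface $\tilde\cC=\bigcup_s\tilde C_s$ is immersed in $\cX$. In the coordinates $(x,y,v,s)$, its two tangent planes at $p$ are spanned by $(0,1,\pm1,0)$ and $(\pm\kappa,*,*,1)$. They are transverse because $\kappa\neq0$. So the image $\cC$ is smooth except for a transverse double point at $p$, and $C_s$ is smooth for $s\neq0$.

Since $\cO_{\tilde\cC}/\cO_\cC$ is supported in codimension 4, and $\cO(-1)$ has no first or second cohomology on $\cX$,
\[
\Ext^1_\cX(I_\cC(1),\cO)=H^0(\tilde\cC,\omega_{\tilde\cC}(-1)).
\]
A trivialization of $\omega_{\tilde\cC}(-1)$ thus defines an extension $\cE$, locally free away from $p$. Choose coordinates at $p$ in which $\cC$ is the pair of planes of Example \ref{nullcorrelation}. The local extension classes of $\cE$ and $\cN$ differ by a unit on each plane. After rescaling $z_1$ these units agree at the origin, so they are restrictions of one unit, and $\cE\cong\cN$. The restriction of $\cE$ to $X_0\setminus\{p\}$ is a nonsplit extension of $I_{\Gamma_0}(1)$ by $\cO$. This extension continues across $p$, since $H^1(\cO)$ vanishes on a punctured ball in $\C^3$, so it is $\cR_0$. This proves (2).

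Let $s\neq0$. Stability again follows from (\ref{serre}). As $\kappa\neq0$, the coordinates $x,y$ restrict to a basis of $H^0(\omega_{C_s})$. Hence $H^1(\cE_s)=0$, and $H^1(\cE_s^*)=H^1(\cE_s(-1))=0$ because $C_s$ is connected. The sections $x,y$ persist along any first order deformation of $C_s$ in $X_s$, so by duality the isomorphism $\cO(1)\cong\omega$ persists too. The deformation therefore solves the linearization of (\ref{plane}) at $\varphi_s$ with $\dot s=0$. It is then tangent to the orbit, and so is trivial. Thus the normal bundle $\cE_s|_{C_s}$ has no sections, and $H^1(\cE_s\otimes I_{C_s})=0$. The sequence
\[
0\to\cE_s^*\to\End\cE_s\to\cE_s\otimes I_{C_s}\to0
\]
finishes the proof.
\end{proof}

There are no other reflexive sheaves nearby, even if $c_3$ is allowed to vary.

\begin{lem}\label{classification}
Let $s_i\to0$, and let $\cG_i$ be stable reflexive sheaves on $X_{s_i}$ which converge in a flat family to a subsheaf $\cF\subset\cR_0$ of finite colength. Then along a subsequence either $\cG_i\cong\cR_{s_i}$, or $s_i\neq0$ and $\cG_i\cong\cE_{s_i}$.
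\end{lem}

\begin{proof}
If the colength is $l$, then $0\leq c_3(\cG_i)=2-2l$. The case $l=0$ is Lemma \ref{Rlemma}, so let $l=1$. Then $\cG_i$ is locally free. Since $H^2(\cF)=0$ and $\chi(\cF)=1$, it has a nonzero section. After rescaling and passing to a subsequence, these sections converge to a nonzero $\sigma\in H^0(\cF)\subset H^0(\cR_0)$. By stability they vanish along curves $C_i$, which are local complete intersections of degree 2 with $\omega_{C_i}\cong\cO(1)$, hence of arithmetic genus 2. As cycles the $C_i$ converge to the zero curve $\Gamma$ of $\sigma$.

We claim that $\Gamma$ is singular at $p$. Otherwise the $C_i$ would be graphs over $\Gamma$ near $p$. The extension classes $\xi_i\in H^0(\omega_{C_i}(-1))$ have no zeros, and on a small circle in $\Gamma$ around $p$ they converge to the extension class of $(\cR_0,\sigma)$. That class has an isolated zero at $p$, which contradicts Hurwitz's theorem.

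In (\ref{localR}) with $s=0$, the differential of the relation at $p$ has image $\langle e_1,e_3\rangle\subset\C^3$. So a section whose $e_2$-component is nonzero at $p$ has a zero curve which is smooth there. Now $H^0(\cR_0)$ is spanned by the section $e_1$ defining $\Gamma_0$, and a lift of $x\in H^0(I_{\Gamma_0}(1))$, which equals $e_2$ modulo $e_1$. Therefore $\Gamma=\Gamma_0$.

It follows that $C_i$ is reduced and irreducible. Along a subsequence the normalizations converge to a stable map of genus at most 2, one component of which is birational to $\Gamma_0$. This component uses up the degree and the genus, so the limit is $\nu$ and the $C_i$ are smooth. By Lemma \ref{Elemma}, $s_i\neq0$, $C_i=C_{s_i}$ and $\cG_i\cong\cE_{s_i}$.
\end{proof}

\subsection{Topology around the singular fibre}

Give $X_s$ its Ricci-flat K\"ahler form in the class $H$. By Moser's argument there is a smooth trivialization $\cX\cong\Delta\times X$, with $X=X_0$, in which this is a fixed form $\omega$. For a loop $\gamma:\R/\Z\to\Delta\setminus\{0\}$, let $E_\gamma$ be the $SO(3)$-bundle over $S^1\times X$ associated to $(\gamma\times\mathrm{id})^*\cE$. Since $p$ has real codimension 8 in $\cX$, all these bundles have
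\begin{equation}\label{classes}
w_2=H \bmod 2,\qquad p_1=c_1^2-4c_2=-7H^2 .
\end{equation}
They are distinguished by an index argument in the spirit of Atiyah and Rees \cite{AR}.

\begin{lem}\label{parity}
If the winding numbers of $\gamma$ and $\gamma'$ have different parity, then $E_\gamma\not\cong E_{\gamma'}$.
\end{lem}

\begin{proof}
Choose a homotopy from $\gamma$ to $\gamma'$ in $\Delta$ transverse to $0$. It has an odd number of zeros. Suppose $E_\gamma\cong E_{\gamma'}$. Pulling back by the homotopy and gluing the ends gives an $SO(3)$-bundle over $T^2\times X$ minus an odd number of points. The cohomology has no torsion, so this lifts to a $U(2)$-bundle $V$, which is isomorphic to $\cN$ around each missing point.

By Example \ref{nullcorrelation}, $V\oplus\underline{\C^2}$ extends to a rank four bundle $V'$ over $T^2\times X$. The first trivial summand gives a section of $V'$ which equals $\alpha$ near each missing point and has no other zeros. Hence $c_4(V')$ is odd, while $c_3(V')=0$. Let $\theta$ generate $H^2(T^2,\Z)$, and let $\theta'\in H^1(T^2,\Z)$ be the class of the homotopy parameter. By (\ref{classes}) we can choose the lift so that
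\[
c_1=H+j\theta,\qquad c_2=2H^2+m\theta H+\theta'\zeta,
\]
with $j,m\in\Z$ and $\zeta\in H^3(X,\Z)$. Then $c_1^4=4j$, $c_1^2c_2=m+4j$ and $c_2^2=4m$. The index of the Dirac operator twisted by $V'$ is
\[
\begin{split}
\frac{c_1^4-4c_1^2c_2+2c_2^2-4c_4}{24}+\frac{(c_1^2-2c_2)\,c_2(X)}{24}
&=\frac{m-3j-c_4}{6}+\frac{11(j-m)}{6}\\
&=\frac{8j-10m-c_4}{6}.
\end{split}
\]
This is an integer, so $c_4(V')$ is even, a contradiction.
\end{proof}

\section{Trapping the instantons}

Choose holomorphic volume forms $\Omega_s$, smooth in $s$, so that $(\omega,\Omega_s)$ is a Calabi-Yau structure. The torsion-free product structures on $\R\times X$ are
\[
\phi_s=dt\wedge\omega+\re\Omega_s,\qquad \psi_s=\tfrac12\omega^2-dt\wedge\im\Omega_s .
\]
For a connection $A$ write $e_A=\iota_{\partial_t}F_A$ and $Q(A)=-\langle F_A\wedge F_A\rangle$. A $\psi_s$-instanton with $e_A=0$ is the pullback of a HYM connection on $X_s$. Every $\psi_s$-instanton satisfies $Q\wedge\phi_s=|F_A|^2\vol$. Also $Q\wedge dt\wedge\omega\leq(|F_A|^2-|e_A|^2)\vol$, since this term involves only the curvature along $X$. So for a $\psi$-instanton with $\psi$ near $\psi_s$,
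\begin{equation}\label{pointwise}
\begin{cases}
Q\wedge\phi_s=(1+O(|\psi-\psi_s|))\,|F_A|^2\vol,\\
Q\wedge\re\Omega_s\geq\big(|e_A|^2-C|\psi-\psi_s|\,|F_A|^2\big)\vol .
\end{cases}
\end{equation}

We use two standard results. The first is the compactness theorem (\cite{Nakajima}\cite{Tian}, and \cite{CW} in the presence of torsion). Let $\psi^i\to\psi$ in $C^{10}_{loc}$, and let $A_i$ be $\psi^i$-instantons with locally bounded energy. Along a subsequence $|F_{A_i}|^2\vol$ converges to a measure $\mu$. The set $\Sigma$ where $\mu$ has positive 3-dimensional density is closed, and the density there has a uniform lower bound. Away from $\Sigma$ the $A_i$ converge modulo gauge in $C^2_{loc}$, and smoothly if the $\psi^i$ do. The same holds for HYM connections on 3-folds, with 2-dimensional density.

The second is due to Bando and Siu \cite{BS}. A HYM connection with $L^2$ curvature on $X_s$ minus a closed set of finite $\mathcal H^2$-measure defines a polystable reflexive sheaf, and extends smoothly wherever this sheaf is locally free. Conversely, a stable reflexive sheaf has a unique such connection. We pass freely between $SO(3)$-connections with $w_2=H$ and $U(2)$-connections whose determinant is the HYM connection on $\cO(1)$. The sheaves arising in this way are stable. Moreover the energy $\int_XQ\wedge\omega$ is given by the usual topological formula in terms of $p_1\cdot H$. Indeed $\omega$ has a primitive of size $O(r)$ near each of the finitely many singular points, so it can be cut off there within its cohomology class at negligible cost.

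Let $A_0$ be the $SO(3)$-connection of $\cR_0$, and for $s\neq0$ let $A_s$ be that of $\cE_s$. The following lemma translates Section 1 into gauge theory. Restricting to curves in order to compare the two kinds of limits is a familiar device (\cf \cite{JunLi}\cite{GSTW}).

\begin{lem}\label{isolation}
As $s\to0$, the $A_s$ converge to $A_0$ modulo gauge, smoothly on compact subsets of $X\setminus\{p\}$.

Moreover there are a closed ball $B$ around $p$ and $\eta,\delta>0$ with the following property. Let $|s|\leq\delta$, and let $\cG$ be a stable rank two reflexive sheaf on $X_s$ with $c_1=H$, locally free outside $B$. If in some gauge its connection is within $2\eta$ of $A_0$ in $C^0(X\setminus B)$, then either $\cG\cong\cR_s$, or $s\neq0$ and $\cG\cong\cE_s$.
\end{lem}

\begin{proof}
Let $\cG_i$ be sheaves on $X_{s_i}$ with $s_i\to0$. Call a stable rank two sheaf on $X_0$ with $c_1=H$ a \emph{weak limit} if, outside a closed set of finite $\mathcal H^2$-measure, the $\bar\partial$-operators converge to it in $C^0_{loc}$ under suitable bundle isomorphisms. We claim that if $\cF,\cF'$ are weak limits and $\cF'$ is reflexive, then $\cF^{**}\cong\cF'$.

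Cut the $X_s$ by two general hypersurfaces of high degree. This gives smooth curves $D_s$, with $D_0$ disjoint from both exceptional sets. The identity maps of $\cG_i|_{D_{s_i}}$, read in the two identifications and normalized in $L^2$, subconverge by elliptic estimates to a nonzero holomorphic map $\cF|_{D_0}\to\cF'|_{D_0}$. By the Enriques-Severi-Zariski lemma for the reflexive sheaf $\mathcal{H}om(\cF,\cF')$, it extends to $X_0$. By stability the extension is an isomorphism in codimension one, which proves the claim.

Now take a subsequential limit of $A_{s_i}$. Its reflexive sheaf is a weak limit of $\cE_{s_i}$, and so is $\cR_0$ by Lemma \ref{Elemma}. So the limit is $A_0$. It has the same energy as $A_{s_i}$, so the limit measure is $|F_{A_0}|^2\vol$, and the convergence is smooth away from $p$.

If the second assertion fails, there are counterexamples $\cG_i$ for which $\eta$, $\delta$ and the radius of $B$ tend to zero. They have $c_2=2H^2$, which is detected outside $B$, and $\cR_0$ is a weak limit. Stable reflexive sheaves with fixed rank, $c_1$ and $c_2$ form a bounded family \cite{Maruyama}, and the relative Gieseker moduli spaces are projective \cite{HL}. So a subsequence has a stable torsion-free flat limit $\cF$, which is also a weak limit. Then $\cF^{**}\cong\cR_0$, and the quotient $\cR_0/\cF$ has finite length because the second Chern classes agree. This contradicts Lemma \ref{classification}.
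\end{proof}

The manifold $X\setminus B$ is simply connected, and $-7H^2$ is not a square in its cohomology. Hence \emph{every connection on $X\setminus B$ with the classes (\ref{classes}) has holonomy $SO(3)$}, and has trivial stabilizer. In particular, a gauge transformation which is almost parallel for $A_0$ is close to the identity. We decrease $\eta$ so that any gauge transformation relating two connections within $2\eta$ of $A_0$ in $C^0(X\setminus B)$ is homotopic to the identity.

Let $Y_L=(\R/L\Z)\times X$ with $L\geq1$. We regard objects on $Y_L$ as periodic objects on $\R\times X$. For a connection on any $SO(3)$-bundle over $Y_L$, put
\[
d(A)=\sup_t\,\inf_\Phi\|\Phi^*A-A_0\|_{C^1([t,t+1]\times(X\setminus B))},
\]
where $\Phi$ runs over bundle isomorphisms on the region indicated. On the set where it is finite, $d$ is continuous in the $C^1$ topology. We decrease $\delta$ so that $d(A_s)<\eta/2$ for $0<|s|\leq\delta$.

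\begin{lem}\label{energy}
There are $\epsilon_0,C>0$, independent of $L$, such that if $\|\psi-\psi_0\|_{C^0}\leq\epsilon_0$, then every $\psi$-instanton on $Y_L$ with $d(A)\leq\eta$ has energy at most $C$ on each $[t_0,t_0+1]\times X$.
\end{lem}

\begin{proof}
As $\omega$ and $\re\Omega_0$ are exact near $B$, there are $t$-independent forms with
\begin{equation}\label{phiprime}
\phi_0=\phi'+d\beta,\qquad \phi'=0\text{ near }\R\times B .
\end{equation}
The curvature is bounded on the support of $\phi'$. With $\chi=1/\cosh(\varrho(t-t_0))$, the first line of (\ref{pointwise}) and $dQ=0$ give
\[
\frac12\int\chi|F_A|^2\leq\int\chi\,Q\wedge\phi_0\leq\frac C\varrho+C\varrho\int\chi|F_A|^2 .
\]
The integrals are over $\R\times X$, and are finite by periodicity. Now fix $\varrho$ small.
\end{proof}

The main analytic step is to exclude nonconstant trajectories.

\begin{prop}\label{limit}
Let $|s|\leq\delta$. Let $\psi^i$ be closed 4-forms on $Y_{L_i}$ with $\|\psi^i-\psi_0\|_{C^0}\leq\epsilon_0$, which converge to $\psi_s$ in $C^{10}_{loc}(\R\times X)$. Let $A_i$ be smooth $\psi^i$-instantons with $d(A_i)\leq\eta$. Then modulo gauge $A_i\to A_s$ in $C^2_{loc}$, on $\R\times X$ if $s\neq0$, and on $\R\times(X\setminus\{p\})$ if $s=0$.
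\end{prop}

\begin{proof}
We may pass to subsequences throughout.

\emph{Step 1.} Let $I$ be a bounded open interval. Suppose that after some translations in $t$, we have $\psi^i\to\psi_s$ in $C^{10}(I\times X)$ and
\begin{equation}\label{static}
\int_{I\times X}|e_{A_i}|^2\to0 .
\end{equation}
We show that the conclusion holds over $I$, and that $Q(A_i)\to Q(A_s)$ in $L^1_{loc}(I\times X)$.

Let $\mu$ be the limit of the energy measures. For any 3-form $\vartheta$ on $X$ we have $|Q\wedge\vartheta|\leq C|e_A||F_A|$, so $Q(A_i)\wedge\vartheta\to0$ in $L^1$. In particular $Q(A_i)\wedge dt\wedge\omega\to\mu$ by (\ref{pointwise}). For $\chi\in C_c^\infty(I)$ and $\zeta\in C^\infty(X)$, the identity $\int Q(A_i)\wedge d(\chi\zeta\omega)=0$ now gives $\int\chi'\zeta\,d\mu=0$. So $\mu=dt\otimes\mu_X$, and the mass of $\mu_X$ is the topological energy of the classes (\ref{classes}).

The blow-up set is therefore $I\times\Sigma_X$, where $\Sigma_X\subset B$ has finite $\mathcal H^2$-measure. The limit connection has $e=0$, so it is pulled back from a HYM connection $A'$ on $X_s\setminus\Sigma_X$. By Lemma \ref{isolation} its reflexive sheaf is $\cR_s$, or else $s\neq0$ and it is $\cE_s$. In either case the energy of $A'$ equals the mass of $\mu_X$. Hence $\mu_X=|F_{A'}|^2\vol$. This gives the $L^1$ convergence, and shows that $\Sigma_X$ contains only singular points of the sheaf.

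If $s\neq0$ the sheaf cannot be $\cR_s$. Otherwise the $A_i$ would converge on a small 5-sphere around an Euler singularity in a slice $\{t\}\times X$. Their bundles extend over the ball, contrary to Example \ref{euler}. So $A'=A_s$.

\emph{Step 2.} Write $\re\Omega_s=\Omega'+d\beta'$ on $X$, with $\Omega'=0$ near $B$. Define
\[
W_i(t)=\int_{\{t\}\times X}\big(cs(A_i,A_0)\wedge\Omega'+Q(A_i)\wedge\beta'\big).
\]
Here $cs$ is the Chern-Simons form, with $d\,cs(A,A_0)=Q(A)-Q(A_0)$. It is computed in any gauge where $A_i$ is within $2\eta$ of $A_0$ on $\{t\}\times(X\setminus B)$. By the choice of $\eta$, the gauge does not affect $W_i$. Since $Q(A_0)\wedge\Omega'=0$ for degree reasons, Stokes' theorem gives
\[
W_i(t_2)-W_i(t_1)=\int_{[t_1,t_2]\times X}Q(A_i)\wedge\re\Omega_s .
\]
The averages $\overline W_i(t)=\int_t^{t+1}W_i$ are uniformly bounded, by Lemma \ref{energy}.

Choose $\ell_i\to\infty$ so slowly that $\ell_i\|\psi^i-\psi_s\|_{C^{10}(|t|\leq\ell_i+1)}\to0$. By (\ref{pointwise}) and Lemma \ref{energy}, whenever $-\ell_i\leq t_1<t_1+1<t_2\leq\ell_i$,
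\begin{equation}\label{excess}
\int_{[t_1+1,t_2]\times X}|e_{A_i}|^2\leq\overline W_i(t_2)-\overline W_i(t_1)+o(1).
\end{equation}
The right side is bounded. So we can find $t_i^\pm\to\pm\infty$, with $|t_i^\pm|\leq\ell_i-2$, such that (\ref{static}) holds on the intervals $(t_i^\pm-1,t_i^\pm+2)$. By Step 1, both $\overline W_i(t_i^+)$ and $\overline W_i(t_i^-)$ converge to the value of the same functional at $A_s$. Applying (\ref{excess}) between $t_i^-$ and $t_i^+$, we find that (\ref{static}) holds on every fixed interval. Step 1 completes the proof.
\end{proof}

\begin{cor}\label{trap}
There is $\epsilon_1\in(0,\epsilon_0)$, independent of $L$, such that if $\psi$ is closed and $\|\psi-\psi_0\|_{C^{10}}\leq\epsilon_1$, then every smooth $\psi$-instanton on $Y_L$ with $d(A)\leq\eta$ has $d(A)\leq\eta/2$.
\end{cor}

\begin{proof}
Take counterexamples with $\epsilon_1\to0$, translate them so that the estimate fails on $[0,1]\times(X\setminus B)$, and apply Proposition \ref{limit} with $s=0$.
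\end{proof}

Fix $k\geq10$ and $0<\epsilon\leq\epsilon_1$, and let $\cU$ be as in Theorem \ref{main}. For $\psi\in\cU$ we define
\[
M(\psi)=\{\text{smooth $\psi$-instantons on $SO(3)$-bundles over $Y_L$ with }d(A)<\eta\}/\cong .
\]
By the corollary these sets form an open and closed part of the moduli space over $\cU$. All their elements have holonomy $SO(3)$.

\section{Crossing the wall}

Decrease $\delta$ once more, so that $\|\psi_s-\psi_0\|_{C^k}<\epsilon/2$ for $|s|\leq\delta$. For a smooth loop $\gamma:\R/\Z\to\{|s|\leq\delta\}$, define a 4-form on $Y_L$ by
\[
\psi_\gamma=\tfrac12\omega^2-dt\wedge\im\Omega_{\gamma(t/L)} .
\]
It is closed, because $\omega$ does not depend on $s$. Let $\cU_\gamma$ be the set of closed 4-forms with $\|\psi-\psi_\gamma\|_{C^k}<1/L$. For large $L$ we have $\cU_\gamma\subset\cU$.

As usual we study the instanton equation through the equation
\begin{equation}\label{monopole}
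d_A\xi+*(F_A\wedge\psi)=0,
\end{equation}
where $\xi$ is a section of the adjoint bundle. Since $d\psi=0$, the Bianchi identity shows that solutions on $Y_L$ have $d_A\xi=0$. So for irreducible $A$ they are exactly the instantons, with $\xi=0$. The linearization in Coulomb gauge is the self-adjoint elliptic operator
\[
\mathcal D_A(\xi,a)=\big(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\big),
\]
and $A$ is \emph{unobstructed} if this is invertible.

\begin{prop}\label{adiabatic}
Suppose that $\gamma$ avoids $0$. For all large $L$ and all $\psi\in\cU_\gamma$, the set $M(\psi)$ has exactly one element. It is unobstructed, and its bundle is $E_\gamma$.
\end{prop}

\begin{proof}
The HYM metrics on the stable bundles $\cE_s$ depend smoothly on $s\neq0$. So there is a connection over $(\Delta\setminus\{0\})\times X$ which restricts to $A_s$ on each fibre. Let $\tilde A$ be its pullback under $t\mapsto\gamma(t/L)$. This is a connection on $E_\gamma$ with
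\[
\|F_{\tilde A}\wedge\psi\|_{C^1}\leq C/L,\qquad d(\tilde A)\leq\eta/2+C/L .
\]

We claim that $\|\sigma\|_{C^{1,\alpha}}\leq C\|\mathcal D_{\tilde A}\sigma\|_{C^{0,\alpha}}$ for large $L$, with $C$ independent of $L$ and $\psi$. If not, Schauder estimates and translations in $t$ produce a nonzero bounded solution of $\mathcal D_{A_s}\sigma=0$ on $\R\times X_s$, for some $s\neq0$. This equation has the form $\partial_t\sigma=D_s\sigma$, where $D_s$ is a self-adjoint elliptic operator on $X_s$. Its kernel is the sum of $H^0$ and $H^1$ of the trace-free endomorphisms of $\cE_s$ (\cf \cite{SW}), which vanishes by Lemma \ref{Elemma}. Expanding in eigensections gives $\sigma=0$, and the claim follows. By self-adjointness $\mathcal D_{\tilde A}$ is invertible. The same argument gives a uniformly bounded inverse for $d_{\tilde A}^*d_{\tilde A}:C^{2,\alpha}\to C^{0,\alpha}$.

The nonlinearity in (\ref{monopole}) is quadratic and of order zero. By the contraction principle there is $r>0$, independent of $L$, such that (\ref{monopole}) has a unique solution $(\tilde A+a,\xi)$ with $d_{\tilde A}^*a=0$ and $\|(\xi,a)\|_{C^{1,\alpha}}\leq r$. This solution has size $O(1/L)$. It is therefore an unobstructed instanton, smooth by elliptic regularity, and it belongs to $M(\psi)$.

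Conversely let $A\in M(\psi)$. Applying Proposition \ref{limit} to arbitrary sequences of translates, we see that on each $[t,t+2]\times X$ the connection $A$ is isomorphic to one which is $C^2$-close to $\tilde A$. The error tends to zero as $L\to\infty$, uniformly in $t$, $\psi$ and $A$. On overlaps these isomorphisms differ by almost parallel gauge transformations, which are close to the identity since the stabilizers are trivial. Patching them with cutoff functions identifies the bundle of $A$ with $E_\gamma$ so that $\|A-\tilde A\|_{C^2}=o(1)$. Using the inverse of $d_{\tilde A}^*d_{\tilde A}$ we put $A$ in Coulomb gauge, with $\|A-\tilde A\|_{C^{1,\alpha}}=o(1)$. So $A$ is the solution found above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma_1$ go once around the circle $|s|=\delta$, and be constant near its base point. Let $\gamma_0$ run through $\gamma_1$ and then back again, at double speed. Put $E_j=E_{\gamma_j}$ and $\cU_j=\cU_{\gamma_j}$. The bundles are not isomorphic by Lemma \ref{parity}, and (1) is Proposition \ref{adiabatic}.

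For (2), consider pairs $(A,\xi)$ on $E_0$ with $d(A)<\eta$, in a Sobolev completion of high order. The gauge group acts freely on them, and on the quotient (\ref{monopole}) defines a smooth family of Fredholm sections of index zero, parametrized by $\tau\in[0,1]$. Its zero set is
\[
Z=\{(\tau,A):A\in M(\psi^\tau)\text{ has bundle }E_0\}.
\]
There is one nondegenerate zero at $\tau=0$, and there is none at $\tau=1$. If $Z$ were compact, this would contradict the homotopy invariance of the mod 2 degree. So $Z$ contains a sequence $(\tau_i,A_i)$ with no convergent subsequence.

By Lemma \ref{energy} we may assume that $\tau_i\to\tau_*$, and that $A_i$ converges to a $\psi^{\tau_*}$-instanton $A_\infty$ away from a blow-up set $\Sigma\subset S^1\times B$. The limit is irreducible, since this is already true on $X\setminus B$. The set $\Sigma$ is not empty, because a smooth limit would belong to $Z$ by Corollary \ref{trap}.

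Suppose that $A_\infty$ were the restriction of a smooth connection on some bundle over $Y_L$. With $\phi'$ as in (\ref{phiprime}), Stokes' theorem would give
\[
\int Q(A_i)\wedge\phi_0=\int Q(A_i)\wedge\phi'\longrightarrow\int Q(A_\infty)\wedge\phi'=\int Q(A_\infty)\wedge\phi_0 .
\]
The integrands $Q(A_i)\wedge\phi_0\geq\frac12|F_{A_i}|^2\vol$ are nonnegative and converge almost everywhere, so they would converge in $L^1$. The limit measure $\mu$ would then be bounded by a multiple of the volume, forcing $\Sigma=\emptyset$. Thus the singularities of $A_\infty$ are non-removable. The form $\phi_0$ is exact near $S^1\times B$, and for small $\epsilon$ it is positive on all $\psi^{\tau_*}$-associative planes. So $S^1\times B$ supports no nonzero closed associative current. This proves (2).

The class of $\psi_\gamma$ depends only on the average of $[\im\Omega_s]$ along $\gamma$, which is the same for $\gamma_0$ and $\gamma_1$. So the segment from $\psi_{\gamma_0}$ to $\psi_{\gamma_1}$ lies in one cohomology class. Finally choose a homotopy $\gamma_\tau$ in $\{|s|\leq\delta\}$ which meets $0$ exactly once, and a short open arc $J\subset\R/\Z$ containing the loop parameter at which this happens. Consider the open set of paths with $\psi^\tau\in\cU_{\gamma_\tau}$. For large $L$, Proposition \ref{limit} with $s\neq0$ bounds the curvature of all instantons in $M(\psi^\tau)$ on the region $t/L\notin J$. So $\Sigma$ lies in the 7-ball $L\bar J\times B$. This proves (3).
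\end{proof}

\begin{rmk}
Parts (1) and (2) also hold if $\gamma_0$ is replaced by a constant loop $s\neq0$, so the path may start at the torsion-free structure $\psi_s$. There the bundle $E_1$ carries \emph{no smooth instanton at all}. Indeed $\int Q\wedge\re\Omega_s=0$ by (\ref{classes}), so an instanton has $e_A=0$ by (\ref{pointwise}). Its stabilizer on a slice is trivial, so it is pulled back from $X$, which would give $E_1\cong E_0$.
\end{rmk}

The proof does not describe the instanton on the wall. The Fueter picture suggests that for a generic path it has a single singular point, at which the family passes from $E_0$ to $E_1$, but we have not proved this. In our example the number of smooth instantons in $M(\psi)$ is the same on both sides once the bundle is forgotten. This suggests that an enumerative theory should count together all bundles which agree away from a point. Whether that is enough for invariance, and how the singular sheaves $\cR_s$ should contribute, remain open.

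\begin{thebibliography}{99}

\bibitem{AR} M. F. Atiyah, E. Rees. Vector bundles on projective 3-space. Invent. Math. 35 (1976).

\bibitem{BS} S. Bando, Y.-T. Siu. Stable sheaves and Einstein-Hermitian metrics. Geometry and analysis on complex manifolds, 39--50, World Scientific, 1994.

\bibitem{Chen} X. Chen. Point singularities and bubbling in degenerations of rank-two bundles on threefolds. arXiv:2606.25110.

\bibitem{ChenSun} X. Chen, S. Sun. Analytic tangent cones of admissible Hermitian-Yang-Mills connections. Geom. Topol. 25 (2021).

\bibitem{CW} X. Chen, R. Wentworth. Compactness for $\Omega$-Yang-Mills connections. Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{DW} A. Doan, T. Walpuski. On counting associative submanifolds and Seiberg-Witten monopoles. Pure Appl. Math. Q. 15 (2019).

\bibitem{DS} S. Donaldson, E. Segal. Gauge theory in higher dimensions, II. Surveys in Differential Geometry 16, International Press, 2011.

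\bibitem{DT} S. Donaldson, R. Thomas. Gauge theory in higher dimensions. The geometric universe, 31--47, Oxford University Press, 1998.

\bibitem{GSTW} D. Greb, B. Sibley, M. Toma, R. Wentworth. Complex algebraic compactifications of the moduli space of Hermitian-Yang-Mills connections on a projective manifold. Geom. Topol. 25 (2021).

\bibitem{GW} D. Gutwein, Y. Wang. The moduli space of conically singular instantons over an SU(3)-manifold. arXiv:2604.06057.

\bibitem{Hamm} H. Hamm. Lokale topologische Eigenschaften komplexer R\"aume. Math. Ann. 191 (1971).

\bibitem{Hartshorne} R. Hartshorne. Stable reflexive sheaves. Math. Ann. 254 (1980).

\bibitem{Haydys} A. Haydys. $G_2$ instantons and the Seiberg-Witten monopoles. arXiv:1703.06329.

\bibitem{HL} D. Huybrechts, M. Lehn. The geometry of moduli spaces of sheaves. Second edition, Cambridge University Press, 2010.

\bibitem{JunLi} J. Li. Algebraic geometric interpretation of Donaldson's polynomial invariants. J. Differential Geom. 37 (1993).

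\bibitem{Li} Y. Li. A note on singular Hermitian Yang-Mills connections. arXiv:1906.10565.

\bibitem{Maruyama} M. Maruyama. On boundedness of families of torsion free sheaves. J. Math. Kyoto Univ. 21 (1981).

\bibitem{Nakajima} H. Nakajima. Compactness of the moduli space of Yang-Mills connections in higher dimensions. J. Math. Soc. Japan 40 (1988).

\bibitem{SW} H. S\'a Earp, T. Walpuski. $G_2$-instantons over twisted connected sums. Geom. Topol. 19 (2015), 1263--1285.

\bibitem{Tian} G. Tian. Gauge theory and calibrated geometry, I. Ann. of Math. 151 (2000), 193--268.

\bibitem{Walpuski} T. Walpuski. $G_2$-instantons, associative submanifolds and Fueter sections. Comm. Anal. Geom. 25 (2017).

\bibitem{Wang} Y. Wang. Deformation of singular connections I: $G_2$-instantons with point singularities. arXiv:1602.05701.

\end{thebibliography}

\end{document}
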